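\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[authoryear,round]{natbib}

\newenvironment{proof}{{\noindent\bf Proof.}}{\hfill $\Box$ \bigskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\one{\mathbf{1}}
\def\D{\mathcal{D}}
\def\Ex{\mathcal{E}}
\def\ve{\varepsilon}
\def\ov{\overline}

\begin{document}

\title{\large\bf Existence and uniqueness of reflecting diffusions in piecewise smooth domains, without the semimartingale restriction}
\author{Claude}
\date{Autonomous unpublished manuscript}
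\maketitle

We prove existence and uniqueness for nondegenerate diffusions with continuous coefficients and varying, oblique directions of reflection in curved, piecewise smooth domains of any dimension. The process need not be a semimartingale, and the domain may have reentrant edges and conical points. We assume that the directions of reflection are transversal to the edges, and that certain exponents, which generalize the parameter of Varadhan and Williams (1985), are less than $2$. The threshold is optimal: if one exponent exceeds $2$, there is no solution for any initial distribution. For a curved polygon and a Lipschitz diffusion matrix, the condition is an inequality between the angles at each corner, and it is necessary and sufficient.

The proof localizes the martingale problem down to its tangent problems. Its main step shows that, near an edge, the resolvent is smoother than the exponent that governs the number of visits to the edge.

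\section{Introduction}

For Brownian motion in a wedge with a constant direction of reflection on each side, existence and uniqueness are completely understood. Let $\alpha$ be the sum of the two angles of reflection divided by the opening of the wedge. A process that spends no time at the corner exists if and only if $\alpha<2$, and it is then unique (\citet{VW85}). It is a semimartingale only when $\alpha<1$ (\citet{Wil85}). \citet{CK24} point out that nothing comparable is available for curved, piecewise smooth domains or cones. The purpose of this paper is to supply such a result.

Most of what is known concerns semimartingales. \citet{TW93} and \citet{DW96} treat Brownian motion in orthants and convex polyhedra with constant directions of reflection. \citet{DI93} allow curved faces and variable data, under a more restrictive condition. \citet{CK19} prove existence in general piecewise smooth domains. Uniqueness has been obtained in a planar cusp (\citet{CK18}), in a domain with one conical point (\citet{CK22}), and for Brownian motion in certain piecewise smooth cones (\citet{Cos23}). \citet{CK24} combine the first two of these results by localization, and so extend the conditions of \citet{DW96} to curved planar domains. Their argument uses the fact that, in the plane, the singular points of the boundary are isolated.

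Obliquely reflecting diffusions that are not semimartingales also arise as limits of queueing models (see e.g.\ \citet{Ram06}, \citet{AB24}), but the results on them rest on special structure. \citet{KW91} consider Brownian motion in a smooth cone with scale invariant reflection. \citet{Ram06} and \citet{KR10} use a Lipschitz continuous extended Skorokhod map. \citet{BCMR17} use the conformal invariance of planar Brownian motion. When the semimartingale conditions fail on a set more complicated than a point, even the formulation of the problem is delicate (see Section 2 of \citet{KR17}).

We work in any dimension, with curved faces, edges of all dimensions, convex or not, and conical points. The reflecting diffusion is defined by a martingale problem whose test functions satisfy the boundary conditions exactly, so that no local time is needed. To each boundary point $x$ we attach a scale invariant tangent problem and an exponent $\alpha(x)$. The main result, Theorem \ref{th:main}, states that the martingale problem is well posed, and stable under perturbation of the data, if all the exponents are less than $2$. If an exponent is larger than $2$ there is no solution, and if an exponent is larger than $1$ no solution is a semimartingale (Theorem \ref{th:sharp}). In the plane we obtain a necessary and sufficient condition (Theorem \ref{th:plane}). The hypothesis always holds for normal reflection (Corollary \ref{th:normal}). It also holds at simple corners with completely-S reflection matrices whose principal minors do not vanish, and this gives uniqueness for the corresponding stochastic differential equation with reflection in every dimension (Corollary \ref{th:S}).

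The difficulty, once the data vary along an edge, is that the process visits the edge infinitely often at different points, and sees different data at each visit. We deal with it as follows. The number of excursions from the edge that reach distance $\ve$ is $O(\ve^{-\beta})$ for every $\beta>\alpha$. We show that, near the edge, the resolvent differs from a test function by $O(\ve^\gamma)$ for some $\gamma>\alpha$. Taking $\beta<\gamma$, the total error in Dynkin's formula due to the visits to the edge vanishes, for every solution. The exponent $\gamma$ comes from a spectral gap for the tangent problem.

Several ingredients are borrowed. The use of the Krein--Rutman theorem is due to \citet{BP87} and \citet{KW91}. The induction on the codimension, and the proof of uniqueness for the tangent problem, follow \citet{TW93}. Approximation by processes that are pushed off the corner goes back to \citet{VW85}, and maximizing over all solutions is the first step of Krylov's Markov selection (see Chapter 12 of \citet{SV79}). The derivation of regularity from a Liouville theorem is the method of \citet{Sim97}; see also \citet{Caf89}.

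We do not treat cusps or degenerate coefficients, which \citet{CK24} allow in the plane, and we ask for more smoothness of the faces than they do. Along edges of positive dimension we assume transversality (Condition \ref{G}), which excludes some of the data of \citet{DW96}. Except in Theorem \ref{th:plane}, the case of an exponent equal to $2$ is left open.

Section \ref{sec:mp} formulates the martingale problem and states its localization properties, whose proofs are in Appendix \ref{sec:app}. Section \ref{sec:main} proves existence and uniqueness. Section \ref{sec:opt} proves optimality and gives geometric conditions.

As for notation, $B_r(x)$ is the open ball, intersected with the state space when appropriate, and $B_r:=B_r(0)$. Open subsets of the state space are relatively open, and $V\Subset U$ means that $\ov V$ is a compact subset of $U$. The exit time from $V$ is $\tau^V$. $C^{1,1}$ is the space of functions with Lipschitz gradient, and $f\asymp g$ means that $f/g$ is bounded above and below by positive constants. The constants $c$ and $C$ may change from line to line.

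\section{Localization for martingale problems in piecewise smooth domains}\label{sec:mp}

In this section we state the assumptions on the domain, the directions of reflection and the coefficients, which are in force throughout. We then define the martingale problem and its tangent problems, and collect the general facts that we need about them.

\begin{condition}\label{D}
$D\subseteq\R^d$ is open and connected. $\ov D$ is the disjoint union of finitely many $C^2$ submanifolds, the {\em strata}, one of which is $D$. For each $x^0\in\ov D$ there are a connected open cone $K$, a partition of $\ov K$ into cones, and a diffeomorphism $\Phi$ of a neighborhood of $x^0$ onto a ball centered at $0$, with $\Phi(x^0)=0$ and $D\Phi(x^0)=I$. Within that ball, $\Phi$ carries $D$ to $K$ and the strata to the cones of the partition. The cone that contains $0$ is a linear subspace $T$. Finitely many boundary points are designated as {\em conical} and satisfy (ii) below. All other points are called {\em polyhedral} and satisfy (i).
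\begin{itemize}
\item[(i)] $\Phi$ is of class $C^2$. Each cone of the partition is invariant under translations by $T$, is a finite union of relatively open convex polyhedral cones, and is open in its linear span. Its closure is a union of cones of the partition.
\item[(ii)] $T=\{0\}$. $\Phi$ is of class $C^1$, and of class $C^2$ away from $x^0$, with $|x-x^0|\,|D^2\Phi(x)|\to0$ as $x\to x^0$.
\end{itemize}
\end{condition}

The {\em depth} of $x^0$ is $d-\dim T$ at a polyhedral point and $d+1$ at a conical point. Points near $x^0$ that are not in its stratum have smaller depth. By dilation, $K$ itself satisfies Condition \ref{D}. The tangent space $T_S(x)$ of a stratum $S$ extends continuously to the polyhedral points of $\ov S$.

\begin{condition}\label{G}
For each stratum $S$ and each polyhedral point $x\in\ov S$, a subspace $N_S(x)$ is given, with $N_S(x)\oplus T_S(x)=\R^d$. Let $\Pi_S(x)$ be the projection onto $N_S(x)$ along $T_S(x)$.
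\begin{itemize}
\item[(i)] $\Pi_S$ is locally Lipschitz, and $N_{S'}(x)\subseteq N_S(x)$ for $x\in S\cap\ov{S'}$.
\item[(ii)] In the chart at a conical point, $\Pi_S(r\,\cdot)$ converges as $r\to0$, in Lipschitz norm on compact subsets of $\ov S-\{0\}$.
\end{itemize}
\end{condition}

\begin{remark}\label{re:G}
$N_S(x)$ is the space of directions in which the process may be pushed at $x\in S$. On a face it is the line spanned by the direction of reflection. At a vertex it is $\R^d$. Thus in the plane, or when the only singular points are conical, (i) just says that the direction of reflection is locally Lipschitz and is not tangent to the boundary. Along an edge, (i) requires the directions of the adjacent faces to lie in a complement of the edge.

Suppose for instance that $D=\bigcap_i\{\psi^i>0\}$ with $\psi^i\in C^2$, and that at each $x\in\partial D$ the unit inward normals $n^i(x)$, $i\in I(x):=\{i:\psi^i(x)=0\}$, are linearly independent. We then say that $D$ has {\em simple corners}. Let $g^i$ be Lipschitz vector fields such that the principal minors of
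\begin{equation}\label{eq:R}
R(x):=\big(n^i(x)\cdot g^j(x)\big)_{i,j\in I(x)}
\end{equation}
do not vanish. Then Condition \ref{G} holds, with $N_S$ spanned by the $g^i$ of the faces that meet along $S$.
\end{remark}

\begin{condition}\label{A}
The matrix $a(x)$ is symmetric, positive definite and continuous on $\ov D$. The vector $b(x)$ is continuous at polyhedral points, and $|x-x^0|\,|b(x)|\to0$ as $x$ tends to a conical point $x^0$.
\end{condition}

We call $\theta:=(a,b,\Pi)$ the {\em data}, and set
\[
Af:=b\cdot\nabla f+\tfrac12\,\mathrm{tr}(aD^2f)\ \mbox{ in }D,\qquad Af:=0\ \mbox{ on }\partial D.
\]
For $U$ open in $\ov D$, the space $\D(U)$ of {\em test functions} consists of the $f\in C^{1,1}(\R^d)$ that are $C^2$ in $D$, are constant near each conical point, have compact support meeting $\ov D$ only in $U$, and satisfy
\begin{equation}\label{eq:bc}
v\cdot\nabla f(x)=0\quad\mbox{for all }v\in N_S(x),\ x\in S,\mbox{ and all strata }S.
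\end{equation}
$\D(U)$ is an algebra, and each $Af$ is bounded and is continuous in $D$.

\begin{definition}\label{def:mp}
A continuous $\ov D$-valued process $X$ is a {\em solution in $U$} if a.s.\ it spends zero time in $\partial D\cap U$, and
\[
M^f(t):=f(X(t))-f(X(0))-\int_0^tAf(X(s))\,ds
\]
is a martingale for all $f\in\D(U)$. For $U=\ov D$ we call $X$ a {\em solution of the martingale problem}. We write $\Gamma^U_x$ for the set of laws of the solutions in $U$ that start at $x$ and are constant after $\tau^U$. The problem is {\em well posed in $U$} if $\Gamma_x^U$ has exactly one element for each $x\in U$.
\end{definition}

\begin{remark}\label{re:SDER}
Let $\sigma\sigma^\top=a$, and let $X$ be a $\ov D$-valued solution of the stochastic differential equation with reflection
\begin{equation}\label{eq:SDER}
dX=b(X)\,dt+\sigma(X)\,dW+g\,d\lambda .
\end{equation}
Here $\lambda$ is continuous and nondecreasing and, $d\lambda$-a.e., $g(t)$ is a unit vector in $N_S(X(t))$, where $S$ is the stratum of $X(t)$ (no restriction is imposed at conical points). By the occupation times formula, $X$ spends zero time in any $C^2$ hypersurface, hence in $\partial D$. It\^o's formula, applied to mollifications of $f$, then shows that $X$ solves the martingale problem. In particular, when uniqueness holds, the solution agrees near a face with the reflecting diffusion of \citet{SV71}.
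\end{remark}

These notions are invariant under the charts of Condition \ref{D}. In the chart at $x^0$, the {\em blow-up} of $\theta$ at $x'\in T$ by $r>0$ is
\[
\big(a(x'+r\,\cdot),\ r\,b(x'+r\,\cdot),\ \Pi(x'+r\,\cdot)\big).
\]
These are the data of the process $r^{-1}(X(r^2\,\cdot)-x')$. The {\em tangent problem} at $x^0$ is the problem on $\ov K$ with diffusion matrix $a(x^0)$, zero drift and projections $\lim_{r\to0}\Pi_S(r\,\cdot)$, which are constant if $x^0$ is polyhedral. It is invariant under dilations and under translations by $T$.

We write $\theta^n\to\theta$ in $U$ if two things hold. First, on compact subsets of $U$ free of conical points, $a^n\to a$ and $b^n\to b$ uniformly and $\Pi^n_S\to\Pi_S$ in Lipschitz norm. Second, at each conical point of $U$ and for all $r_n\to0$, the blow-ups of $\theta^n$ by $r_n$ converge in the same sense to the tangent data of $\theta$. It follows that, in the chart at any $x^0\in U$, the blow-ups of $\theta^n$ at $x^n\in T$ by $r_n$ converge in $\ov K$ to the tangent data of $\theta$, whenever $x^n\to0$ and $r_n\to0$.

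\begin{lemma}\label{th:test}\hfill
\begin{itemize}
\item[(i)] For each compact $F\subseteq U$ there is $\chi\in\D(U)$ with $0\le\chi\le1$ and $\chi=1$ near $F$.
\item[(ii)] In the chart at $x^0\in U$, every linear function on $T$ agrees, on a neighborhood of $0$ in $T$, with an element of $\D(U)$.
\item[(iii)] If $\theta^n\to\theta$ in $U$, every $f\in\D(U)$ is the limit in $C^{1,1}$ of test functions for $\theta^n$ that vanish on $\ov D$ outside a fixed compact subset of $U$.
\end{itemize}
\end{lemma}

\begin{proof} See Appendix \ref{sec:app}. \end{proof}

\begin{lemma}\label{th:loc}\hfill
\begin{itemize}
\item[(i)] The set $\{(x,P):P\in\Gamma^U_x\}$ is Borel. Solutions in $U$ are preserved by conditioning and shifting at a stopping time, and by pasting a measurable family of solutions at a stopping time.
\item[(ii)] Let $\theta^n\to\theta$ in $U$ and $V\Subset U$. If $X^n$ is a solution in $U$ for $\theta^n$ starting in $V$, then $\{X^n(\cdot\wedge\tau^V)\}$ is tight.
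\item[(iii)] Well-posedness in $U$ implies well-posedness in each open subset of $U$. If $\ov V$ is compact and the problem is well posed in a neighborhood of each point of $V$, then it is well posed in $V$.
\item[(iv)] For a tangent problem, $\ov V$ need not be compact in (iii), and under each law in $\Gamma_x^V$,
\begin{equation}\label{eq:tail}
\P\big(\sup_{s\le t}|X(s)|\ge R\big)\le Ct/R^2,\qquad R>2|x|.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof} See Appendix \ref{sec:app}. \end{proof}

We also use two classical facts about It\^o processes with bounded drift and bounded, uniformly elliptic diffusion matrix (see \citet{Bas98}, Sections I.8 and V.7; the drift is removed by Girsanov's theorem). The {\em support theorem} says that such a process follows any given continuous path from its starting point, within any given accuracy, with positive probability. The estimate of \citet{KS79} says that, from any point of $B_1$, it hits any closed subset of $B_1$ of measure at least $|B_1|/3$ before leaving $B_2$, with probability bounded below in terms of $d$ and the bounds on the coefficients.

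\section{Existence and uniqueness of reflecting diffusions in a $d$-dimensional, piecewise smooth domain}\label{sec:main}

In this section we define the exponents and prove the main theorem, by induction on the depth. We first estimate the number of visits to a stratum (Lemma \ref{th:tube}), which gives stability and existence. We then prove uniqueness and a Liouville theorem for the tangent problem (Lemmas \ref{th:tanuniq} and \ref{th:liou}). From these we derive a regularity estimate (Proposition \ref{th:reg}) and finally uniqueness (Proposition \ref{th:uniq}).

In the chart at $x^0\in\partial D$ we use linear coordinates $x=(y,z)$ such that
\[
T=\R^m\times\{0\},\qquad N_S(x^0)=\{0\}\times\R^{d-m},
\]
where $S$ is the stratum of $x^0$. At a conical point, $m=0$ and $z=x$. We write $X=(Y,Z)$ and
\[
\tau_0:=\inf\{t:Z(t)=0\},\qquad \tau_R:=\inf\{t:|Z(t)|\ge R\},\quad R>0 .
\]

\begin{definition}\label{def:sub}
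Subcritical points are defined by induction on the depth. Points of $D$ are subcritical. Let $x^0\in\partial D$, and suppose that every point of $\ov K-T$ is subcritical for the tangent problem at $x^0$. The {\em exponent} $\alpha(x^0)$ is then the number $\alpha\ge0$ such that the solution of the tangent problem in $\ov K-T$ satisfies
\begin{equation}\label{eq:alpha}
\P_{(y,z)}(\tau_R<\tau_0)\asymp(|z|/R)^{\alpha},\qquad 0<|z|\le R.
\end{equation}
The point $x^0$ is {\em subcritical} if $\alpha(x^0)$ is defined and $\alpha(x^0)<2$.
\end{definition}

That this solution exists, is unique and satisfies (\ref{eq:alpha}) for some $\alpha$ is proved in the course of the induction. On a face $\alpha=1$, and on an edge of codimension $2$ it is the positive part of the parameter of Varadhan and Williams (Proposition \ref{th:comp}).

\begin{theorem}\label{th:main}
Assume Conditions \ref{D}, \ref{G} and \ref{A}. Let $D$ be bounded and let every point of $\partial D$ be subcritical. Then, for every initial distribution, the martingale problem has a solution, which is unique in law. The solution is a Feller, strong Markov process.

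Moreover, if $\theta^n\to\theta$ in $\ov D$ and $X^n$ are solutions for $\theta^n$ whose initial distributions converge to $\nu$, then $X^n$ converges in law to the solution for $\theta$ with initial distribution $\nu$.
\end{theorem}

We prove the following two statements by induction on $k$. They refer to arbitrary domains and data, and to any open set $U$ whose points are all subcritical for $\theta$ and have depth at most $k$.
\begin{itemize}
\item[$(C_k)$] If $\theta^n\to\theta$ in $U$, $X^n$ is a solution in $U$ for $\theta^n$, and $X^n\Rightarrow X$, then $X$ is a solution in $U$ for $\theta$.
\item[$(W_k)$] The problem is well posed in a neighborhood of each point of $U$.
\end{itemize}
To prove $(C_k)$ it suffices to show that $X$ spends zero time in $\partial D\cap U$. Indeed $M^f(t)$ is then a bounded functional of the path that is a.s.\ continuous, and the martingale property passes to the limit by Lemma \ref{th:test} (iii). In particular $(C_0)$ holds. $(W_0)$ is the theorem of \citet{SV79} on continuous, nondegenerate coefficients.

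We begin with two consequences of $(C_k)$.

\begin{lemma}\label{th:acc}
Assume $(C_k)$. Let $x^0$ be subcritical, of depth at most $k$, and let $\theta^n\to\theta$ near $x^0$. In the chart at $x^0$, let $B'\Subset K\cap B_1$ be a ball. There is $p>0$ such that, for all small $r$ and large $n$, every solution in $B_{4r}$ for $\theta^n$ has the following properties. From $B_r$, it enters $rB'$ before leaving $B_{2r}$ with probability at least $p$. From $B_{2r}$, it leaves $B_{2r}$ by time $r^2$ with probability at least $p$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $p\to0$, $r\to0$ and $n\to\infty$, blow them up by $r$, and stop them on leaving $B_3$. By Lemma \ref{th:loc} (ii) and $(C_k)$, a subsequence converges to a solution in $B_3$ of the tangent problem. This solution visits $K$ at arbitrarily small times, and $K\cap B_2$ and $K\cap B_3$ are connected. By the support theorem, the event in question (entering $B'$ before leaving $B_2$, or $\sup_{t\le1}|X(t)|>2$) has positive probability. Both events are open in path space, so this is a contradiction.
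\end{proof}

A bounded, universally measurable function $u$ on $V$ is called {\em $M$-harmonic} if, for each $x\in V$ and $\delta>0$, there is a solution $X$ in $V$ starting at $x$ such that
\[
|\E u(X(\tau))-u(x)|\le\delta+M\,\E\tau
\]
for all integrable stopping times $\tau\le\tau^{V'}$ and all open $V'\Subset V$.

\begin{lemma}\label{th:equi}
Assume $(C_k)$. Let $\theta^n\to\theta$ in $V$, where the points of $V$ are subcritical for $\theta$ and have depth at most $k$. If $u_n$ is $M$-harmonic in $V$ for $\theta^n$ and $\sup_n\|u_n\|_\infty<\infty$, then a subsequence of $\{u_n\}$ converges locally uniformly to a continuous function.
\end{lemma}

\begin{proof}
Work in the chart at a point of $V$. Choose $B'$ so that the concentric ball of twice the radius is relatively compact in $K\cap B_1$. Let $o_n(r)$ be the oscillation of $u_n$ on $B_r$. On some compact set $F\subseteq rB'$ with $|F|\ge|rB'|/3$, the function $u_n$ stays on one side of the midpoint of its range over $B_{3r}$. Let $r$ be small and $n$ large. By Lemma \ref{th:acc} and the Krylov--Safonov estimate, a solution starting in $B_r$ hits $F$ before $\tau^{B_{2r}}$ with probability at least some $p'>0$, and $\E\tau^{B_{2r}}\le r^2/p$. Stopping at the first of these two times gives
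\[
o_n(r)\le(1-p'/2)\,o_n(3r)+Mr^2/p .
\]
Hence $\lim_{r\to0}\limsup_no_n(r)=0$ at every point of $V$, and the Arzel\`a--Ascoli argument applies.
\end{proof}

From here through Proposition \ref{th:uniq} we assume $(C_{k-1})$ and $(W_{k-1})$, and we work in the chart at a point $x^0$ of depth $k\ge1$. Let $\Sigma:=\{z:(0,z)\in\ov K,\ |z|=1\}$.

\begin{lemma}\label{th:KR}
Suppose that the points of $\ov K-T$ are subcritical for the tangent problem, so that this problem is well posed in $\ov K-T$.
\begin{itemize}
\item[(i)] From any $(y,z)\in\ov K-T$, a.s.\ $|Z|$ takes values larger than $|z|$ and values smaller than $|z|$ at arbitrarily small times.
\item[(ii)] For $f\in C(\Sigma)$ let $Qf(z):=\E_{(0,z)}[f(Z(\tau_2)/2);\,\tau_2<\tau_0]$. There are $\alpha\ge0$, $\eta>0$, a strictly positive $\psi\in C(\Sigma)$ and a probability measure $\mu$ on $\Sigma$ such that $Q\psi=2^{-\alpha}\psi$ and
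\begin{equation}\label{eq:gap}
\|Q^nf-2^{-\alpha n}\mu(f)\psi\|_\infty\le C\,2^{-(\alpha+\eta)n}\|f\|_\infty .
\end{equation}
In particular (\ref{eq:alpha}) holds.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The vector $(0,z)$ is tangent to the stratum of $(y,z)$, so the tangent cone at $(y,z)$ is invariant under translations in that direction. It therefore contains balls on both sides of the tangent hyperplane to the level set of $|z|$. By Lemma \ref{th:acc} at $(y,z)$, with $r\to0$, each of the two events has probability at least some $p>0$ for every solution. These events belong to ${\cal F}_{0+}$, so conditioning on the complement of one of them would give a solution for which it has probability $0$. Hence both have probability $1$.

(ii) The function $x\mapsto\E_x[f(Z(\tau_2)/2);\tau_2<\tau_0]$ is $0$-harmonic in $\{0<|z|<2\}$. By Lemma \ref{th:equi}, $Q$ is a compact operator on $C(\Sigma)$. The set $K\cap\{|z|<2\}$ is connected, so the support theorem shows that $Qf>0$ everywhere if $f\ge0$ and $f\not\equiv0$. For such an operator, the theorem of \citet{KR50} states that the spectral radius is a positive, algebraically simple eigenvalue, with a strictly positive eigenfunction and a positive eigenmeasure, and that the rest of the spectrum lies in a smaller disk. Since $\|Q\|\le1$, this gives (\ref{eq:gap}). By scaling, translation invariance and the strong Markov property, $Q^n1(z)=\P_{(y,z)}(\tau_{2^n}<\tau_0)$, and (\ref{eq:alpha}) follows.
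\end{proof}

Now suppose that $x^0$ is subcritical, and fix $\beta$, $\gamma$ and $\gamma'$ with
\begin{equation}\label{eq:exps}
\alpha<\beta<\gamma<\min(2,\alpha+\eta),\qquad \max(\gamma,1)<\gamma'<2 .
\end{equation}
Given $\ve>0$, let $\sigma_1:=\tau_0$, let $\sigma_j'$ be the first time after $\sigma_j$ at which $|Z|=\ve$, and let $\sigma_{j+1}$ be the first zero of $Z$ after $\sigma_j'$.

\begin{lemma}\label{th:tube}
Let $\theta^n\to\theta$ in a neighborhood $U$ of $x^0$. There are $r_0$, $n_0$ and $C$ with the following property. Let $n\ge n_0$ and $0<\ve\le R$, and let $X$ be a solution in $U$ for $\theta^n$ that starts in $B_{r_0}$ with $|Z(0)|\le R$. Then, with $\zeta:=\tau^{B_{r_0}}$,
\begin{align}
\E\int_0^{\tau_R\wedge\zeta}\one_{\{|Z(t)|\le\ve\}}\,dt&\le C\ve^2(R/\ve)^\beta,\label{eq:time}\\
\E\,\#\{j:\sigma_j<\tau_R\wedge\zeta\}&\le C(R/\ve)^\beta.\label{eq:count}
\end{align}
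\end{lemma}

\begin{proof}
A {\em step} from a point with $|z|=s>0$ is the path up to $\tau_{2s}$. Call it {\em $L$-good} if it lasts less than $Ls^2$, and $|Z|>s/L$ and $|Y-Y(0)|<Ls$ throughout. We claim that, for suitable $L$, $r_0$ and $n_0$, every solution starting in $B_{r_0}-T$ satisfies
\begin{equation}\label{eq:step}
\E\big[\psi(Z(\tau_{2s})/2s);\ \mbox{the step is $L$-good}\big]\ge2^{-\beta}\psi(z/s).
\end{equation}
If not, take counterexamples with $L=j$, $r_0=j^{-2}$ and $n\ge j$, and blow them up at $(y,0)$ by $s$. We may assume that the new starting points converge to $(0,z^*)$, $z^*\in\Sigma$. Since $Q\psi>2^{-\beta}\psi$, the tangent process from $(0,z^*)$ satisfies (\ref{eq:step}) with strict inequality for some $L_0>1$. Stop the blown-up processes on leaving $\{1/(2L_0)<|z|<3,\ |y|<2L_0\}$. They are tight. By $(C_{k-1})$ and $(W_{k-1})$, each limit point agrees in law with the tangent process until it leaves this set. By Lemma \ref{th:KR} (i), the functional in (\ref{eq:step}) with $L=L_0$ is lower semicontinuous at almost every limit path. This is a contradiction, and the claim follows.

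Starting with $|z|=s\le R$, perform steps until $\lceil\log_2(R/s)\rceil$ have been made, or one is not good, or one ends outside $B_{r_0}$. By (\ref{eq:step}), the value after $i$ steps of
\[
2^{\beta i}\,\psi(Z/|Z|)\,\one_{\{\mbox{\scriptsize all steps so far are good}\}}
\]
is a submartingale. So all the steps are good with probability at least $c(s/R)^\beta$. In that case $Z$ does not vanish before $\tau_R\wedge\zeta$. Moreover, only a bounded number of initial steps can then meet $\{|z|\le2s\}$, so the time spent in that set before $\tau_R\wedge\zeta$ is at most $C_1s^2$.

Applying this at the times $\sigma_j'$ gives (\ref{eq:count}). Next let $s\le R$, and apply it at the first entrance to $\{s/2\le|z|\le s\}$ and whenever the time spent in that set reaches a multiple of $2C_1s^2$. This shows that the expected time spent there before $\tau_R\wedge\zeta$ is at most $Cs^2(R/s)^\beta$. Summing over $s=2^{-i}\ve$, $i\geq 0$, gives (\ref{eq:time}), because $\beta<2$ and no time is spent in $T$.
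\end{proof}

\begin{remark}\label{re:tube}
For the tangent problem, scaling shows that (\ref{eq:time}) and (\ref{eq:count}) hold with $\zeta=\infty$.

Apart from its last sentence, the proof uses only the conditional law of the process from a stopping time to the next visit to $T$. Suppose that $\theta^n=\theta$ and that all points near $x^0$ are subcritical. Then, by $(W_{k-1})$, such a piece of path can be continued if it has been stopped early. So the estimates also hold for solutions stopped on leaving an open set $V\subseteq B_{r_0}$, with $\zeta=\tau^V$.
\end{remark}

\begin{proposition}\label{th:exist}
$(C_k)$ holds. If all points near $x^0$ are subcritical, then, for $r_0$ small, $\Gamma_x^{B_{r_0}}\ne\emptyset$ for every $x\in B_{r_0}$.
\end{proposition}

\begin{proof}
Let $X^n\Rightarrow X$ be as in $(C_k)$. By $(C_{k-1})$, $X$ spends zero time at the boundary points of $U$ of depth less than $k$. Let $x^0\in U$ have depth $k$, and let $q\geq 0$ be rational. The time spent in $\{|z|<\ve\}$ between $q$ and the next exit from $B_{r_0}$ is a lower semicontinuous functional of the path. By (\ref{eq:time}) with $R=r_0$, its mean is at most $C\ve^{2-\beta}$ for $X^n$, hence also for $X$. Let $\ve\to0$ and cover the points of depth $k$ by countably many such balls. This proves $(C_k)$.

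For existence, fix $v=(0,z)\in K$ with $|z|=1$. Define $X^\delta$ as follows. Off $T$ it follows the solution in $B_{r_0}-T$. When it is at $x'\in T$, it moves at constant speed, in time $\delta^2$, to $x'+\delta\,\Pi_S(x')v$ (to $\delta v$ at a conical point). Since $\Pi_S(x')v-v\in T$, this point lies in $K$ and has $|z|=\delta$. The process is stopped on leaving $B_{r_0}$.

By the proof of Lemma \ref{th:tube}, the expected number of moves is $O(\delta^{-\beta})$, and the expected time spent in $B_{r_0}\cap\{|z|<\ve\}$ is $O(\ve^{2-\beta}+\delta^{2-\beta})$. By (\ref{eq:bc}), a test function changes by $O(\delta^2)$ during a move. So $M^f$, stopped on leaving $B_{r_0}$, differs from a martingale by a process whose supremum has mean $O(\delta^{2-\beta})$. As in Lemma \ref{th:loc} (ii), $X^\delta$ is tight as $\delta\to0$. A limit point spends zero time in $T\cap B_{r_0}$ by the bound just given. It spends zero time in the rest of $\partial K\cap B_{r_0}$ by $(C_{k-1})$, applied in the sets $B_{r_0}\cap\{|z|>\ve\}$. Hence it is a solution in $B_{r_0}$, and we stop it at its exit time.
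\end{proof}

\begin{lemma}\label{th:tanuniq}
The tangent problem at $x^0$ is well posed in $\ov K$.
\end{lemma}

\begin{proof}
By Proposition \ref{th:exist} and scaling, there are solutions in every $B_R$. Letting $R\to\infty$ gives existence, by (\ref{eq:tail}), tightness and $(C_k)$.

Let $X$ be any solution starting in $T$. By Remark \ref{re:tube}, $\tau_1<\infty$ a.s. Take $\ve=2^{-n}$ and let $\mu_n$ be the finite measure on $\Sigma$ defined by
\[
\mu_n(f):=\E\sum_{j:\,\sigma_j'<\tau_1}f(2^nZ(\sigma_j')).
\]
Exactly one of the excursions counted here reaches $|z|=1$. Therefore $\E f(Z(\tau_1))=\mu_n(Q^nf)$ and $1=\mu_n(Q^n1)$. Taking the ratio and letting $n\to\infty$, we see from (\ref{eq:gap}) that $Z(\tau_1)$ has law $\mu$. By scaling,
\begin{equation}\label{eq:exit}
Z(\tau_R)/R\mbox{ has law }\mu,\mbox{ for every $R>0$ and every solution starting in }T.
\end{equation}

Now let $X$ be any solution starting at $x$. Form $X^\ve$ by deleting the time intervals $[\sigma_j,\sigma_j')$, together with the increments of $Y$ over them. By (\ref{eq:exit}), translation invariance and well-posedness in $\ov K-T$, the process $X^\ve$ consists of an initial piece followed by i.i.d.\ pieces, the last of which may be infinite. Its law depends only on $x$, $\ve$ and the data.

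All the spaces $N_{S'}$ of the tangent problem lie in $\{0\}\times\R^{d-m}$. So $y_i$ and $y_iy_l$ are locally test functions, and $Y$ is a Brownian motion with constant covariance. The time deleted before $t$ is at most $\int_0^t\one_{\{|Z(s)|\le\ve\}}ds$, which tends to $0$. The deleted increments of $Y$ form a martingale whose quadratic variation is at most a constant times the deleted time. Thus $X^\ve\to X$ locally uniformly in probability, and the law of $X$ is determined.
\end{proof}

\begin{lemma}\label{th:liou}
Let $v\in C(\ov K)$ satisfy $|v(x)|\le C(1+|x|)^{\gamma'}$, and $\E_xv(X(t))=v(x)$ for all $x$ and $t$, where $X$ is the tangent process. Suppose that
\begin{equation}\label{eq:growth}
\inf_{c\in\R,\,p\in\R^m}\ \sup_{B_R}|v-c-p\cdot y|\le CR^\gamma,\qquad R\ge1.
\end{equation}
Then $v=c+p\cdot y$ for some $c$ and $p$.
\end{lemma}

\begin{proof}
First suppose that $v$ depends only on $z$, that $v(0)=0$, and that $|v(z)|\le C(1+|z|)^\gamma$. Let $v_n:=v(2^n\,\cdot)|_\Sigma$. Since $v(Z)$ is a martingale, optional stopping gives $v_n=Qv_{n+1}$. Starting from $T$ and using (\ref{eq:exit}), it also gives $\mu(v_n)=0$. By (\ref{eq:gap}),
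\[
\|v_n\|_\infty=\|Q^jv_{n+j}\|_\infty\le C\,2^{-(\alpha+\eta)j}\,2^{\gamma(n+j)}\longrightarrow0\quad\mbox{as }j\to\infty.
\]
So every $v_n$ vanishes, and $v=0$ by optional stopping. This settles the case $m=0$.

Let $m\ge1$. Choose $\ve>0$ so that the matrix $a'$, obtained from $a(x^0)$ by subtracting $\ve^2I$ from its $y$-block, is positive definite. Let $X'$ be a solution for $a'$, and let $W$ be an independent standard Brownian motion in $T$. Test functions are stable under translation and mollification in $y$, so $X'+\ve W$ is a solution for $a(x^0)$, with the same component $Z$. The same holds for the tangent problem at any point of $\ov K$, because $T$ is tangent to all the strata. By induction on the depth, $a'$ and $a(x^0)$ therefore have the same exponents. So $X'$ exists and is unique in law, by Lemma \ref{th:tanuniq}.

Let $G_t$ be the density of $\ve W(t)$, and start $X'$ at $(0,z)$. Then
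\[
v(y,z)=\E\int v\big(w+Y'(t),Z'(t)\big)\,G_t(w-y)\,dw .
\]
By (\ref{eq:tail}), $|D_y^2v(y,z)|=O(t^{\gamma'/2-1})$ as $t\to\infty$. Hence $v=v^0(z)+y\cdot v^1(z)$. By (\ref{eq:growth}), both $v^0(z)-v^0(0)$ and $v^1(z)-v^1(0)$ are $O((1+|z|)^\gamma)$. The components of $v^1$ are differences of translates of $v$, so they are constant by the first part of the proof. Since $Y$ is a martingale, the first part then applies to $v^0$ as well.
\end{proof}

By Lemma \ref{th:test} (ii) there is $\pi=(\pi_1,\dots,\pi_m)$, whose components are test functions, such that $\pi(y,0)=y$ for small $y$. By (\ref{eq:bc}), $D\pi(0)(y,z)=y$. Let $x'\in T$ and $M>0$, and let $u$ be $M$-harmonic in $B_\rho(x')$. For $s\le\rho$ define
\[
\Ex(s):=\min_{c\in\R,\,p\in\R^m}\Big\{\sup_{B_s(x')}\big|u-c-p\cdot(\pi-\pi(x'))\big|+(M+|p|)s^2\Big\}.
\]
The function $\Ex$ is positive and nondecreasing. Let $(c_s,p_s)$ be a minimizer, and set $\ell_s:=c_s+p_s\cdot(\pi-\pi(x'))$. For $x'$ and $\rho$ small, comparing $\ell_s$ and $\ell_{2s}$ on $T\cap B_s(x')$ gives
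\begin{equation}\label{eq:coef}
|c_{2s}-c_s|+s|p_{2s}-p_s|\le C\Ex(2s).
\end{equation}
Suppose that $R=2^J\le\rho/s$ and that $\Ex(2^js)\le\Lambda2^{j\gamma}$ for $0\le j\le J$. Since $\sum_{j\le J}2^{j\gamma}2^{J-j}\le CR^{\gamma'}$, summing (\ref{eq:coef}) yields
\begin{equation}\label{eq:chain}
\sup_{B_{Rs}(x')}|u-\ell_s|+s|p_{Rs}-p_s|\le C\Lambda R^{\gamma'}.
\end{equation}

\begin{proposition}\label{th:reg}
There are $r_1$ and $C$ such that, for all $x'\in T\cap B_{r_1}$, $\rho\le r_1$ and $M>0$, and all $M$-harmonic functions $u$ in $B_\rho(x')$,
\[
\Ex(s)\le C(s/\rho)^\gamma\,\Ex(\rho),\qquad 0<s\le\rho .
\]
\end{proposition}

\begin{proof}
Otherwise there are $x^n\to0$, $\rho_n\to0$, $M_n$, $u_n$ and $s_n'$ for which the inequality fails with $C=n$. Choose $s_n\in[s_n',\rho_n]$ at which $s^{-\gamma}\Ex_n(s)$ is at least half of its supremum over that interval, and let $\Lambda_n:=\Ex_n(s_n)$. Then
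\begin{equation}\label{eq:max}
\Ex_n(Rs_n)\le2R^\gamma\Lambda_n,\qquad1\le R\le\rho_n/s_n .
\end{equation}
Also $(\rho_n/s_n)^\gamma\ge n/2$, because $\Ex_n$ is nondecreasing. For fixed $R=2^J$ and large $n$, (\ref{eq:max}) and (\ref{eq:chain}) give
\[
(M_n+|p_{s_n}|)s_n^2\le R^{-2}\Ex_n(Rs_n)+s_n^2|p_{Rs_n}-p_{s_n}|\le\big(2R^{\gamma-2}+Cs_nR^{\gamma'}\big)\Lambda_n .
\]
Letting $n\to\infty$ and then $R\to\infty$, we obtain
\begin{equation}\label{eq:small}
(M_n+|p_{s_n}|)s_n^2=o(\Lambda_n).
\end{equation}

Set
\[
v_n(x):=\Lambda_n^{-1}(u_n-\ell_{s_n})(x^n+s_nx).
\]
By (\ref{eq:chain}), $|v_n|\le CR^{\gamma'}$ on $B_R$ for each $R\ge1$ and all large $n$. Since $A\pi$ is bounded, (\ref{eq:small}) shows that $v_n$ is $M_n'$-harmonic for the blown-up data, with $M_n'\to0$. By Lemma \ref{th:equi}, a subsequence converges locally uniformly on $\ov K$ to a continuous function $v$. By (\ref{eq:coef}), the rescaled functions $\Lambda_n^{-1}(\ell_{Rs_n}-\ell_{s_n})(x^n+s_n\,\cdot)$ converge, along subsequences, to affine functions of $y$. So (\ref{eq:max}) implies (\ref{eq:growth}).

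Fix $x$, and take the solutions from $x$ given by the definition of $M_n'$-harmonicity, with $\delta=1/n$. By $(C_k)$ and Lemma \ref{th:tanuniq}, they converge to the tangent process up to the exit from any ball. Hence $v(x)=\E_xv(X(t\wedge\tau^{B_R}))$ for all but countably many $R>|x|$. By (\ref{eq:tail}) and $\gamma'<2$ we may let $R\to\infty$. Lemma \ref{th:liou} now gives $v=c+p\cdot y$.

Finally, use the pair $(c_{s_n}+\Lambda_nc,\ p_{s_n}+\Lambda_np/s_n)$ in the definition of $\Ex_n(s_n)$. The supremum is $o(\Lambda_n)$ because $v_n\to v$. The other term is at most $o(\Lambda_n)+|p|s_n\Lambda_n$, by (\ref{eq:small}). So $\Lambda_n=o(\Lambda_n)$, which is absurd.
\end{proof}

\begin{proposition}\label{th:uniq}
$(W_k)$ holds.
\end{proposition}

\begin{proof}
It is enough to consider a point $x^0\in U$ of depth $k$. Take a test function $\chi$ with $0\le\chi\le1$ and $\chi(x^0)=1$, such that $V:=\{x\in\ov D:\chi(x)>0\}\Subset B_{r_0\wedge r_1}$. Write $\zeta:=\tau^V$. By Proposition \ref{th:exist}, the sets $\Gamma_x^V$ are nonempty, and by Remark \ref{re:tube}, $\E\zeta<\infty$ under each of their elements. Fix $\lambda>0$ and a bounded continuous function $\varphi$. For $t<\zeta$ let
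\[
\kappa(t):=\exp\Big(-\int_0^t\chi(X(s))^{-2}ds\Big),
\]
and let $\kappa(t):=0$ for $t\geq\zeta$. Then $\kappa(t)\to0$ as $t\uparrow\zeta$. Indeed, where $\int_0^\zeta\chi(X)^{-2}ds<\infty$, It\^o's formula shows that $\log\chi(X(t))$ has a finite limit at $\zeta$, whereas $\chi(X(\zeta))=0$. Define
\begin{align*}
u(x)&:=\sup_{P\in\Gamma_x^V}\E^P\int_0^\zeta e^{-\lambda t}\kappa(t)\varphi(X(t))\,dt,\\
G(t)&:=\int_0^te^{-\lambda s}\kappa(s)\varphi(X(s))\,ds+e^{-\lambda t}\kappa(t)\,u(X(t)).
\end{align*}
We will show that every $P\in\Gamma_x^V$ attains the supremum.

By Lemma \ref{th:loc} (i), $u$ is universally measurable and admits universally measurable $\delta$-optimal selections (\citet{BS78}, Propositions 7.47 and 7.50). Let $V'\Subset V$ be open, $\zeta':=\tau^{V'}$, and let $\tau\le\zeta'$ be a stopping time. Pasting and conditioning at $\tau$ give, respectively,
\begin{equation}\label{eq:dpp}
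\E^PG(\tau)\le u(x)\ \mbox{ for all }P\in\Gamma_x^V,\qquad
\E^PG(\tau)\ge u(x)-\delta\ \mbox{ if $P$ is $\delta$-optimal}.
\end{equation}
In particular $u$ is $M$-harmonic in each relatively compact open subset of $V$, with $M$ depending on the subset. All the laws in $\Gamma_x^V$ agree up to $\tau_0\wedge\zeta'$, by $(W_{k-1})$. So (\ref{eq:dpp}) also gives $\E^PG(\tau_0\wedge\zeta')=u(x)$ for every $P\in\Gamma_x^V$.

Fix $x\in V'$ and $P\in\Gamma_x^V$. By the last identity and conditioning, the increments of $G(\cdot\wedge\zeta')$ over $[0,\sigma_1]$ and over the intervals $[\sigma_j',\sigma_{j+1}]$ have mean zero. Since $G$ is bounded,
\begin{equation}\label{eq:tele}
\E G(\zeta')-u(x)=\sum_j\E\big[G(\sigma_j'\wedge\zeta')-G(\sigma_j);\ \sigma_j<\zeta'\big].
\end{equation}

To estimate a term of this sum, consider a solution starting at $x'\in T\cap V'$, and let $\tau:=\tau_\ve\wedge\zeta'$. The constants below do not depend on $x'$, $\ve$ or the solution. By (\ref{eq:time}) with $R=\ve$, $\E\tau\le C\ve^2$. Up to additive constants, the components of $\pi$ and the function $|\pi-\pi(x')|^2$ are test functions. Moreover $|X(\tau)-x'|\le|\pi(X(\tau))-\pi(x')|+C|Z(\tau)|$. Therefore
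\begin{equation}\label{eq:mom}
|\E\pi(X(\tau))-\pi(x')|\le C\ve^2,\qquad\E|X(\tau)-x'|^2\le C\ve^2 .
\end{equation}
Fix $\rho\le r_1$ smaller than half the distance from $V'$ to $\ov K-V$. Proposition \ref{th:reg} gives $\Ex(s)\le Cs^\gamma$ for $s\le\rho$. Hence, for $\ve<\rho/2$,
\begin{equation}\label{eq:exp}
|p_\ve|\le C\ve^{\gamma-2},\qquad|u-\ell_\ve|\le C\ve^\gamma\big(1+\ve^{-2}|\cdot-\,x'|^2\big)\quad\mbox{on }V.
\end{equation}
The second bound follows from (\ref{eq:chain}) on $B_{\rho/2}(x')$, and from the first bound elsewhere. By (\ref{eq:mom}) and (\ref{eq:exp}), $|\E u(X(\tau))-u(x')|\le C\ve^\gamma$. Since $|G(\tau)-u(X(\tau))|\le C\tau$, the $j$th term of (\ref{eq:tele}) is at most $C\ve^\gamma\,\P(\sigma_j<\zeta')$ in absolute value. By (\ref{eq:count}) with $R=r_0$,
\[
|\E G(\zeta')-u(x)|\le C\ve^{\gamma-\beta}.
\]
Let $\ve\to0$ and then $V'\uparrow V$. Since $\kappa(\zeta')\to0$, $P$ attains the supremum.

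As $\lambda$ is arbitrary, $\E^P[\kappa(t)\varphi(X(t))]$ is the same for all $P\in\Gamma_x^V$. By conditioning, so is $\E^P[\kappa(t_n)\prod_i\varphi_i(X(t_i))]$ for $t_1<\dots<t_n$. Since $\kappa(t)>0$ on $\{t<\zeta\}$, all these laws agree on ${\cal F}_t\cap\{t<\zeta\}$, for each $t$. The paths are continuous and constant after $\zeta$, so the laws coincide.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th:main}.}
Propositions \ref{th:exist} and \ref{th:uniq} complete the induction. Well-posedness follows from $(W_{d+1})$ and Lemma \ref{th:loc} (iii). General initial distributions and the strong Markov property follow from Lemma \ref{th:loc} (i). The convergence statement follows from Lemma \ref{th:loc} (ii), $(C_{d+1})$ and uniqueness. With $\theta^n=\theta$ it gives the Feller property.
\hfill$\Box$

\section{Optimality and geometric conditions}\label{sec:opt}

In this section we first show that the threshold $2$ cannot be raised, and that exponents larger than $1$ lead outside the class of semimartingales. We then compute or bound the exponents in several situations. The first two results do not require $D$ to be bounded.

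\begin{lemma}\label{th:upper}
Suppose that $\alpha:=\alpha(x^0)$ is defined, and let $0<\beta<\alpha$. There are $r_0$ and $C$ such that, in the chart at $x^0$ and with $\zeta:=\tau^{B_{r_0}}$, every solution starting at $(y,z)\in B_{r_0}-T$ satisfies
\begin{equation}\label{eq:upper}
\P(\tau_R<\tau_0\wedge\zeta)\le C(|z|/R)^\beta .
\end{equation}
Every solution, with any initial distribution, hits $T\cap B_r$ with positive probability, for each $r\le r_0$.
\end{lemma}

\begin{proof}
For the tangent process let
\[
h(z):=2^{\alpha n}\,\E_{(0,z)}\big[\psi(2^{-n}Z(\tau_{2^n}));\,\tau_{2^n}<\tau_0\big],\qquad0<|z|\le2^n .
\]
This does not depend on the integer $n$. The function $h$ is positive and continuous, $h(2z)=2^\alpha h(z)$, and $h(Z)$ is a local martingale before $\tau_0$. Set $H:=h^{\beta/\alpha}$, so that $H\asymp|z|^\beta$.

Let now a step from a point with $2^n\le|z|<2^{n+1}$ last until $|Z|$ leaves $(2^{n-1},2^{n+2})$, or time $4^n$ elapses, or $X$ leaves a fixed ball of the chart. For the tangent process, $h(Z)$ is not a.s.\ constant at the end of a step, by the support theorem. By Jensen's inequality, a step therefore strictly decreases the mean of $H(Z)$. Blow up by $2^n$ as in the proof of (\ref{eq:step}); the value at the end of the step is an a.s.\ continuous functional, by Lemma \ref{th:KR} (i). We obtain $r_0$ and $q<1$ such that, for every solution starting in $B_{r_0}-T$, the mean of $H(Z)$ at the end of the step is at most $qH(z)$.

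Repeat steps as long as they start in $B_{r_0}$, and let $s_j$ be the value of $|Z|$ at the start of the $j$th step. Then $\E\sum_js_j^\beta\le C|z|^\beta$. If $\tau_R<\tau_0\wedge\zeta$, some $s_j$ is at least $R/4$. This proves (\ref{eq:upper}).

By Jensen's inequality, the bound on the sum also holds with $\min(\beta,2)$ in place of $\beta$. So the total duration of the steps, which is at most $\sum_js_j^2$, tends to $0$ in probability as $z\to0$, uniformly over solutions. By Lemma \ref{th:test} (i), the probability of leaving $B_r$ by time $t$, starting from $B_{r/2}$, is $O(t)$. Hence, from a point close enough to $0$, with positive probability there are infinitely many steps, all inside $B_{r}$, and $T\cap B_r$ is hit. Finally, every solution enters every ball in $D$ with positive probability, by the support theorem.
\end{proof}

\begin{theorem}\label{th:sharp}
Suppose that $\alpha(x^0)$ is defined for some $x^0\in\partial D$.
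\begin{itemize}
\item[(i)] If $\alpha(x^0)>2$, the martingale problem has no solution, whatever the initial distribution.
\item[(ii)] If $\alpha(x^0)>1$, no solution is a semimartingale.
\end{itemize}
\end{theorem}

\begin{proof}
Let $l:=2$ in case (i) and $l:=1$ in case (ii), and take $l<\beta<\alpha(x^0)$. Suppose that $X$ is a solution and, in case (ii), a semimartingale. By Lemma \ref{th:upper} and conditioning, we may assume that it starts in $T\cap B_{r_0}$, with $r_0$ as small as we please. For a stopping time $0<\zeta_1\le\zeta$, let $J_\ve:=\#\{j:\sigma_j'<\zeta_1\}$. We claim that $\zeta_1$ can be chosen so that $\E J_\ve\le C\ve^{-l}$.

In case (i) take $\zeta_1:=\zeta\wedge1$. By tightness of the blow-ups, if $r_0$ and $c$ are small, then after each $\sigma_j'<\zeta$ the process stays off $T$ for a time $c\ve^2$ with conditional probability at least $1/2$. The claim follows.

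In case (ii), let $\phi:=|z|$ at a polyhedral point, and let $\phi$ be the distance from $x^0$ in the original coordinates at a conical point. Then $\phi\asymp|z|$, and $\phi(X(\cdot\wedge\zeta))$ is a continuous semimartingale. Choose $\zeta_1$ so that its martingale part and the variation of its other part are bounded up to $\zeta_1$. The increments of $\phi(X(\cdot\wedge\zeta_1))$ over the intervals $[\sigma_j,\sigma_j']$ sum to at least $c\ve J_\ve$, and the mean of this sum is bounded. The claim follows again.

By (\ref{eq:upper}), $\P(\tau_R<\zeta_1)\le C(\ve/R)^\beta\,\E J_\ve$, which tends to $0$ with $\ve$ for every $R>0$. So $X$ stays in $T$ during $[0,\zeta_1]$, contrary to Definition \ref{def:mp}.
\end{proof}

At a point of depth $2$ where $K$ is the product of $T$ and a wedge, make the linear change of the variable $z$ that turns the $z$-block of $a(x^0)$ into the identity. Let $\xi\in(0,2\pi)$ be the opening of the resulting wedge. Let $\vartheta_1,\vartheta_2\in(-\pi/2,\pi/2)$ be the angles between the inward directions of reflection and the inward normals, counted positive towards the corner.

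\begin{proposition}\label{th:comp}\hfill
\begin{itemize}
\item[(i)] At depth $1$, $\alpha=1$. At a point of depth $2$ as above,
\[
\alpha=\max\{0,(\vartheta_1+\vartheta_2)/\xi\}.
\]
In particular, such a point is subcritical if $\xi\ge\pi/2$, and so whenever the edge is reentrant.
\item[(ii)] Let $\alpha(x^0)$ be defined. Suppose that, for the tangent problem, there is a function $w$ that agrees locally on $\ov K-T$ with test functions and satisfies $w\asymp|z|^2$, $|\nabla w|\le C|z|$, and $Aw\ge c>0$ in $K$. Then $\alpha(x^0)<2$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) At depth $1$, $Z$ is a one-dimensional Brownian motion up to $\tau_0$. At depth $2$ it is the reflecting Brownian motion in the wedge, by Remark \ref{re:SDER}. Let $\alpha_0:=(\vartheta_1+\vartheta_2)/\xi$. \citet{VW85} show that if $\alpha_0\le0$ this process is unbounded and never hits the corner, so that $\alpha=0$. They also show that if $\alpha_0>0$ it hits the corner a.s., and that, in polar coordinates, $r^{\alpha_0}\cos(\alpha_0\phi-\vartheta_1)$ is positive, harmonic and satisfies the boundary conditions. Optional stopping gives $\alpha=\alpha_0$.

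(ii) Since $Aw\ge c$, $\tau_R\wedge\tau_0$ has finite mean. For $q<1$ close to $1$,
\[
Aw^q=qw^{q-1}\Big(Aw-(1-q)\frac{\nabla w\cdot a\nabla w}{2w}\Big)\ge0 .
\]
Hence $|z|^{2q}\le CR^{2q}\,\P(\tau_R<\tau_0)$, and $\alpha\le2q$.
\end{proof}

\begin{theorem}\label{th:plane}
Let $D\subseteq\R^2$ be a bounded domain whose boundary consists of finitely many disjoint Jordan curves. Assume Conditions \ref{D}, \ref{G} and \ref{A}, with no conical points and with $a$ Lipschitz. If
\[
\vartheta_1+\vartheta_2<2\xi\quad\mbox{at every corner},
\]
the martingale problem is well posed. Otherwise it has no solution, whatever the initial distribution.
\end{theorem}

\begin{proof}
In view of Theorems \ref{th:main} and \ref{th:sharp} and Proposition \ref{th:comp}, only a corner with $\alpha=2$ remains. By Lemma \ref{th:upper} it suffices to show that no solution starts there.

In the chart, $h:=r^2\cos(2\phi-\vartheta_1)$ is a quadratic form, $h\asymp|x|^2$ on $\ov K$, and $h$ is harmonic and satisfies (\ref{eq:bc}) for the tangent problem. On each side $S$, the field $\omega:=\Pi_S^\top\nabla h=(\Pi_S-\Pi_S(0))^\top\nabla h$ has size $O(r^2)$ and Lipschitz constant $O(r)$ in $B_r$. Apply the extension in the proof of Lemma \ref{th:test} to the pieces of $\omega$ in a dyadic partition of unity. This gives $w$, of class $C^2$ in $K$, with $\nabla w=\omega$ on the sides and $|D^jw|\le C|x|^{3-j}$ for $j\le2$. Then $f:=h-w$ satisfies (\ref{eq:bc}) and, near $0$,
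\[
f\asymp|x|^2,\qquad|\nabla f|\asymp|x|,\qquad|Af|\le C|x|.
\]
The function $F:=f-f^{5/4}$ agrees on $\ov K$, near $0$, with a test function. It vanishes only at $0$ and satisfies $F\geq0$ and $AF\le C|x|-c|x|^{1/2}\le0$ near $0$. So a solution starting at $0$ stays at $0$, contrary to Definition \ref{def:mp}.
\end{proof}

\begin{corollary}\label{th:normal}
Let $D$ be bounded and satisfy Condition \ref{D}. Let $N_S(x)$ be the orthogonal complement of $T_S(x)$ for some Lipschitz Riemannian metric. Then the conclusions of Theorem \ref{th:main} hold for all $a$ and $b$ satisfying Condition \ref{A}.
\end{corollary}

\begin{proof}
Condition \ref{G} holds; part (ii) follows from Condition \ref{D} (ii). Each tangent problem has normal reflection for a constant metric. Let $w$ be the squared distance from $T$ in that metric. Its gradient for the metric is $2(0,z)$, which is tangent to every stratum. So $w$ satisfies (\ref{eq:bc}), and $Aw$ is a positive constant in $K$. By Proposition \ref{th:comp} (ii) and induction on the depth, all points are subcritical.
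\end{proof}

Recall that a matrix is {\em completely-S} if each of its principal submatrices maps some nonnegative vector to a strictly positive one.

\begin{corollary}\label{th:S}
Let $D$ be a bounded domain with simple corners, let the $g^i$ be Lipschitz, and assume Condition \ref{A}. Suppose that, for every $x\in\partial D$, the matrix $R(x)$ in (\ref{eq:R}) is completely-S and its principal minors do not vanish. Then the conclusions of Theorem \ref{th:main} hold, and uniqueness in law holds for (\ref{eq:SDER}).
\end{corollary}

\begin{proof}
After a linear change of variables, each tangent problem is posed on the product of $T$ and an orthant, with a constant, completely-S reflection matrix. For such a matrix, \citet{TW93} construct a semimartingale reflecting Brownian motion $Z$ in the orthant. Adjoining a suitably correlated Brownian motion $Y$ gives a semimartingale solution of the tangent problem, by Remark \ref{re:SDER}. By Theorem \ref{th:sharp} (ii), applied to $K$, and induction on the depth, all exponents are defined and are at most $1$. Now apply Theorem \ref{th:main} and Remark \ref{re:SDER}.
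\end{proof}

\begin{example}
Let $D$ be the intersection of two balls in $\R^d$, $d\ge3$, whose boundaries cross. Let $g^1$ and $g^2$ be inward Lipschitz fields such that $\xi<\vartheta_1+\vartheta_2<2\xi$ at every point of the edge. The three angles may vary along the edge, and the components of the $g^i$ along the edge are arbitrary. The first inequality implies $\det R\neq0$, so Condition \ref{G} holds. By Theorems \ref{th:main} and \ref{th:sharp}, the reflecting diffusion exists, is unique in law, and is not a semimartingale. If the angles of reflection are increased so that $\vartheta_1+\vartheta_2>2\xi$ at some point of the edge, it ceases to exist.
\end{example}

\appendix
\section{Proofs of Section \ref{sec:mp}}\label{sec:app}

\noindent{\bf Proof of Lemma \ref{th:test}.}
For $0\le j\le d-1$ let $F_j$ be the union of the strata of dimension at most $j$, and let $F_{-1}:=\emptyset$. Suppose that $f$ has all the properties of an element of $\D(U)$, except that (\ref{eq:bc}) is known only on $F_{j-1}$. We correct $f$ so that (\ref{eq:bc}) holds on $F_j$.

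Let $\omega:=\Pi_S^\top\nabla f$ on each stratum $S\subseteq F_j$. The field $\omega$ vanishes on $F_{j-1}$ and near the conical points. If $\dim S=j$, then $\Pi_S^\top\nabla f$ is Lipschitz on $\ov S$, is orthogonal to $T_S$, and vanishes on $\ov S-S$ by Condition \ref{G} (i). After multiplying $\omega$ by the elements of a partition of unity, we may work in the chart at a polyhedral point.

For closed convex polyhedral cones $P$ and $P'$, the error bound of \citet{Hof52} gives $\mathrm{dist}(x,P\cap P')\le C\,\mathrm{dist}(x,P')$ for $x\in P$. The sets $\ov S$ and $F_j-S$ are finite unions of such cones, and their intersection is $\ov S-S$. Let $\Lambda$ bound the Lipschitz norms of $\omega$ on the sets $\ov S$. Then $|\omega(x)|\le C\Lambda|x-x'|$ for $x\in S$ and $x'\in F_j-S$, while $\omega(x)\cdot(x'-x)=0$ for $x,x'\in S$. Hence
\[
|\omega(x)-\omega(x')|\le C\Lambda|x-x'|,\qquad|\omega(x)\cdot(x'-x)|\le C\Lambda|x-x'|^2,\qquad x,x'\in F_j .
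\]
These are the hypotheses of Whitney's extension theorem (\citet{Ste70}, Chapter VI). It yields $w\in C^{1,1}(\R^d)$, smooth off $F_j$ and of norm at most $C\Lambda$, with $w=0$ and $\nabla w=\omega$ on $F_j$. The last two properties survive multiplication by a smooth cutoff equal to $1$ near the support of $\omega$. Cut off in this way, return to the original coordinates and sum over the partition of unity. We obtain $w$ such that $f-w$ has the same properties as $f$ and satisfies (\ref{eq:bc}) on $F_j$. Doing this for $j=0,\dots,d-1$ produces an element of $\D(U)$.

(i) Since $w=0$ on $F_j$, each correction can be made uniformly small by supporting the cutoffs close to $F_j$. Start from a smooth function equal to $1$ near $F$, and compose the result with a smooth map into $[0,1]$ that is $0$ near $0$ and $1$ near $1$.

(ii) There is nothing to prove if $T=\{0\}$. Otherwise start from a linear function times a cutoff supported in the chart. The corrections with $j<\dim T$ are zero, and the others vanish on $T$.

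(iii) Start from $f$ and perform the corrections for $\Pi^n$, with partitions of unity and cutoffs that do not depend on $n$. At each stage, $\omega$ is the sum of $(\Pi_S^n-\Pi_S)^\top\nabla f$ and of a term that is linear in the gradients of the earlier corrections. By induction on $j$, it tends to $0$ in Lipschitz norm, and so the corrections tend to $0$ in $C^{1,1}$.
\hfill$\Box$\bigskip

\noindent{\bf Proof of Lemma \ref{th:loc}.}
(i) For each integer $l$, choose countably many pairs $(f,Af)$ that are dense, for locally uniform convergence on $\ov D$ and on $D$ respectively, among the pairs bounded by $l$. For a process that spends zero time in $\partial D\cap U$, the martingale property for these functions implies it for all of $\D(U)$. The zero time condition says that $\int_0^t\one_{\partial D\cap U}(X(s))\,ds$ is a martingale. Thus solutions are defined by countably many martingale conditions, and the usual arguments apply (\citet{SV79}, Sections 6.1 and 6.2).

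(ii) By Lemma \ref{th:test} (i) and the Stone--Weierstrass theorem, $\D(U)$ is dense in $C(\ov V)$. By Lemma \ref{th:test} (iii), for $f\in\D(U)$ the process $f(X^n(\cdot\wedge\tau^V))$ is the sum of a martingale, a uniformly Lipschitz process, and an error whose supremum tends to $0$ in mean. Tightness follows from Theorems 3.9.1 and 3.9.4 and Remark 3.9.5 of \citet{EK86}.

(iii) Let $X$ be a solution in $V$. Multiply a test function by the functions of Lemma \ref{th:test} (i), and exhaust $V$ by compact sets. This shows that $M^f(\cdot\wedge\tau^V)$ is a martingale for every $f\in\D(\ov D)$. If the problem is well posed in $U\supseteq V$, its solutions depend measurably on the starting point, by (i). So each element of $\Gamma_x^V$ extends, by pasting, to the element of $\Gamma_x^U$. This proves the first assertion.

For the second, let $V'\Subset V$. Cover $\ov{V'}$ by finitely many open subsets of $V$ in which the problem is well posed, and let $2\delta$ be a Lebesgue number of the cover. Up to $\tau^{V'}$, the law of a solution is determined, and can be constructed by pasting, from one displacement of size $\delta$ to the next. For every test function $f$, the process $f(X)$ has a limit at any finite accumulation point of these times, and test functions separate points. So the times do not accumulate. Now let $V'\uparrow V$. For the same reason, and because $\ov V$ is compact, $X$ has a limit at $\lim\tau^{V'}$ whenever this time is finite. The limit lies outside $V$, and we obtain the unique element of $\Gamma_x^V$.

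(iv) Take $\chi\in\D(B_1)$ with $0\leq\chi\leq1$ and $\chi=1$ on $\ov{B_{1/2}}$. Then $\chi(\cdot/R)$ is a test function and $|A\chi(\cdot/R)|\le C/R^2$. This gives (\ref{eq:tail}), which rules out explosion in the construction above.
\hfill$\Box$

\end{document}
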